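\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\Db}{\mathsf{D}^{\mathrm b}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
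\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Stably rational Gushel--Mukai fourfolds]
{Stably rational Gushel--Mukai fourfolds\\ of discriminant 52}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the vector bundles on a K3 surface of degree 52 that correspond
to spinor bundles on an associated Gushel--Mukai fourfold. We prove that
they are Lagrangian quotients of a trivial orthogonal bundle, and that
their maps to a fixed semirigid bundle form a stably rational variety.
As an application, every smooth complex Gushel--Mukai fourfold $X$ of
discriminant 52 is stably rational: both the Hilbert square $X^{[2]}$
and $X\times\P^4$ are rational.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a \textsl{Gushel--Mukai (GM) fourfold}, that is, a smooth
complex four-dimensional intersection of the cone over
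$\Gr(2,5)\subset\P^9$ with a $\P^8$ and a quadric. All GM fourfolds are
unirational, and it is an open problem to decide which of them are
rational or stably rational. Debarre, Iliev, and Manivel \cite{DIM}
describe the Noether--Lefschetz divisors in their moduli space. One says
that $X$ has \textsl{discriminant} $d$ if $H^{2,2}(X,\Z)$ has a primitive
sublattice of rank 3 and discriminant $d$ containing the classes
restricted from the grassmannian. The first discriminants for which $X$
has an associated K3 surface are
\[
d=10,\ 20,\ 26,\ 34,\ 50,\ 52,\ 58,\ \dots
\]
and these fourfolds are the natural candidates for rationality, see
\cite{DIM}, \cite{KP}, \cite{PPZ}. Constructions going back to Roth give
rationality for $d=10$, see \cite[\S7]{DIM}, and Hoff and Staglian\`o
\cite{HS} prove it for $d=20$. Staglian\`o \cite{St} finds rational
examples with $d=26$ and $34$, which are not shown to fill out divisors.
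In the other direction, Benedetti, Manivel, and Perrin \cite{BMP} prove
that the very general GM fourfold is irrational. For cubic fourfolds, a
recent preprint \cite{OAI} announces that an associated K3 surface of
large degree does not suffice for rationality, so a construction working
in all degrees should not be expected.

\smallskip

We know of no Noether--Lefschetz divisor in the literature, other than
those of discriminants 10 and 20, whose members have been shown to be
even stably rational. Our main result settles the stable rationality
problem in discriminant 52.

\begin{theoremintro}\label{thm:main}
Every smooth complex Gushel--Mukai fourfold $X$ of discriminant $52$ is
stably rational. More precisely, $X^{[2]}$ and $X\times\P^4$ are rational.
\end{theoremintro}

These fourfolds form a nonempty divisor in the 24-dimensional moduli space
\cite[\S8]{DIM}. We do not determine whether $X$ itself is rational.

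The proof uses neither a special surface in $X$ nor computer algebra. The
Hilbert square $X^{[2]}$ is birational to a Severi--Brauer fibration over
the $\P^5$ of quadrics containing $X$, whose Brauer class is the
obstruction to a universal spinor bundle. By Perry, Pertusi, and Zhao
\cite{PPZ}, the Kuznetsov component of $X$ is the derived category of a K3
surface $S$, and we use the theorem of Bayer and Bridgeland \cite{BB} to
identify the spinor bundles with stable bundles $F$ of rank 10 on $S$.
These are fixed by the reflection of Markman \cite{Mar} and O'Grady
\cite{OG}; fixed loci of such involutions on smooth moduli spaces are
studied by Flapan, Macr\`i, O'Grady, and Sacc\`a \cite{FMOS}. The maps from
$F$ to a fixed semirigid bundle of rank 8 form a conic bundle over $\P^5$
with the required Brauer class. We show that such a map has kernel
$\OO_S^{\oplus2}$ and degenerates along a scheme of length 5, and that
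these schemes are parametrized by a $\P^4$. This gives a second fibration
of the conic bundle, from which stable rationality follows.

\section{Quadrics containing a Gushel--Mukai fourfold}\label{sec:quadrics}

We work over $\C$, and $\P(V)$ denotes the space of lines in $V$. In this
section $X$ is an \textsl{ordinary} GM fourfold. Thus $X$ is a quadric
section of $M=\Gr(2,V_5)\cap\P(W)$, where the hyperplane
$W\subset\bigwedge^2V_5$ is defined by a 2-form of rank 4. We write $\cU$
for the tautological subbundle and $U_x\subset V_5$ for its fiber at $x$.

The quadrics containing $X\subset\P(W)=\P^8$ form a space $V_6$. It contains
$V_5$ as the space of Pl\"ucker quadrics $w\mapsto v\wedge w\wedge w$. Any
$q\in V_6\smallsetminus V_5$ cuts out $X$ on $M$, so its vertex is disjoint
from the smooth variety $X$. In $\P(V_6)\smallsetminus\P(V_5)$, the quadrics
of corank $\geq1$ form an irreducible hypersurface, those of corank $\geq2$
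a nonempty surface, those of corank $\geq 3$ a finite set, and none has
corank $\geq4$, see \cite[\S3, App.~B]{DK}. Let $K=\C(\P(V_6))$, and let
$\alpha\in\Br(K)$ be the class of the even Clifford algebra of the generic
quadric.

\subsection{The Hilbert square}

\begin{prop}\label{prop:SB}
The function field of $X^{[2]}$ is isomorphic to that of a
three-dimensional Severi--Brauer variety over $K$ of class $\alpha$.
\end{prop}

\begin{proof}
Fix a line $\ell=\P(u\wedge V_3)\subset X$, where $u\in V_3\subset V_5$. Let
$\Sigma$ be the variety of pairs $([q],P)$, where $q\notin V_5$ and $P$ is a
$\P^3$ with $\ell\subset P\subset\{q=0\}$. Its fiber over $[q]$ is the variety
of isotropic planes in the five-dimensional quadratic space
$\ell^\perp/\ell$, which has the same corank as $q$. This fiber has dimension
3 in corank $\leq2$ and dimension 4 in corank 3. So $\Sigma$ has a unique
component of dimension $\geq 8$, and it has dimension 8. Since
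$\ell^\perp/\ell$ is Witt equivalent to $q$, the generic fiber is a
Severi--Brauer threefold of class $\alpha$, by the exceptional isomorphism
$B_2=C_2$ \cite[\S15.C]{KMRT}. It remains to construct a generically injective
map $X^{[2]}\dashrightarrow\Sigma$.

Let $x,y\in X$ be general. Since $X$ spans $\P(W)$, we have
$U_x\cap V_3=U_y\cap V_3=0$ and $u\wedge x\wedge y\neq0$. The line $xy$ is then
skew to $\ell$; put $P=\langle\ell,x,y\rangle$. Suppose that the Pl\"ucker
quadric of $v\in V_5$ contains $P$. From $v\wedge x\wedge u\wedge V_3=0$ we get
$v\in U_x+\C u$, and likewise $v\in U_y+\C u$. Hence $v\in\C u$, and
$v\wedge x\wedge y=0$ forces $v=0$. Thus $V_5$ maps isomorphically onto the
five-dimensional space of quadrics in $P$ through $\ell$, $x$, and $y$. It
follows that a unique $[q]\in\P(V_6)$ contains $P$, that $q\notin V_5$, and that
$P\cap M=\ell\cup\{x,y\}$. So $\{x,y\}\mapsto([q],P)$ is generically injective.
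\end{proof}

To pass from $X^{[2]}$ to $X$ we use the residual point construction on a
cubic, as in Galkin--Shinder \cite{GS}.

\begin{lemma}\label{lem:square}
If $X$ has discriminant $52$, then $X^{[2]}$ is birational to $X\times\P^4$.
\end{lemma}

\begin{proof}
The Schubert classes $\sigma_{1,1}$ and $\sigma_2-\sigma_{1,1}$ have Gram matrix
$\mathrm{diag}(2,2)$ on $X$, and their orthogonal complement is even
\cite[\S5]{DIM}. Complete them to a basis of the lattice of discriminant 52 by
a class $\gamma$ having intersection numbers $\epsilon,\epsilon'\in\{0,1\}$ with
them. Then $4\gamma^2-2\epsilon-2\epsilon'=52$, which forces
$\epsilon=\epsilon'=1$. The class $\gamma$ is algebraic, by the integral Hodge
conjecture for GM fourfolds \cite{Per}.

For $V_4\subset V_5$ the generic hyperplane, $D=X\cap\Gr(2,V_4)$ is a smooth
quartic del Pezzo surface over $\C(\P(V_5^\vee))$, of class $\sigma_{1,1}$. It has
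a zero-cycle of degree $\gamma.\sigma_{1,1}=1$, hence a rational point
\cite{Bru}. So $D$ is unirational \cite{Man} and has a rational point off its
lines; blowing this up gives a smooth cubic surface $D'$. Sending two points of
$D'$ to their line and its third point shows that $\Sym^2D$ is birational to
$D\times\P^2$. Finally, the total space of $D$ is a $\P^2$-bundle over $X$. That
of $\Sym^2D$ is birational to $X^{[2]}$, since a general pair $x,y$ determines
$V_4=U_x+U_y$.
\end{proof}

\subsection{Spinor bundles}

We recall some facts from \cite{Ott}. Let $\cS$ be the spinor bundle, of rank 8,
on a smooth quadric $Q^7=\{q_0=0\}\subset\P^8$. There are exact sequences
\begin{equation}\label{eq:spinor}
0\to\OO_{\P^8}(-2)^{16}\to\OO_{\P^8}(-1)^{16}\to\cS\to0,\qquad
0\to\cS\to\OO_{Q^7}^{16}\to\cS(1)\to0.
\end{equation}
On a smooth section $Q^6$, the bundle $\cS$ splits into two bundles of rank 4. On
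a smooth section $Q^5$ it becomes $\cT^{\oplus2}$, where $\cT$ is the spinor bundle
of $Q^5$, which satisfies the analogue of \eqref{eq:spinor} with 8 in place of 16.
Both $\cS$ and $\cT$ are simple and carry nondegenerate bilinear forms with values
in $\OO(-1)$. The form is \emph{symmetric} on $\cS$ and \emph{skew-symmetric} on
$\cT$, the fibers being the spin representations of $\mathrm{Spin}_7$ and
$\mathrm{Spin}_5$.

Write a quadric $q\in V_6\smallsetminus V_5$ of corank $\leq2$ as $q_0\circ g$, where
$g:W\to\C^9$ has nondegenerate image. Then $g$ defines a morphism $X\to Q^7$, and we
put $\cS_q=g^*\cS$. In corank 2 we have $\cS_q=\cT_q^{\oplus2}$ with $\cT_q=g^*\cT$.
A quadratic form over a discrete valuation ring can be diagonalized, so a
one-parameter specialization of $q$ lifts, after base change, to a specialization
of $g$, and hence of $\cS_q$. The \textsl{Kuznetsov component} of $X$ is
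\[
\Ku(X)=\langle\OO_X,\cU^\vee,\OO_X(1),\cU^\vee(1)\rangle^\perp\subset\Db(X).
\]

\begin{lemma}\label{lem:spinor}
The bundles $\cS_q$ lie in $\Ku(X)$ and satisfy $\chi(\cS_q,\cS_q)=-8$. We have
$\Hom(\cS_q,\cS_{q'})=0$ if $[q]\neq[q']$. The bundles $\cS_q$ in corank $0$ and
$\cT_q$ in corank $2$ are simple.
\end{lemma}

\begin{proof}
The matrix in \eqref{eq:spinor} has determinant $q_0^8$, so it gives a resolution
\[
0\to\OO_M(-2)^{16}\to\OO_M(-1)^{16}\to\cS_q\to0.
\]
As $\OO_M(-j)$ and $\cU_M(-j)$ are acyclic for $1\leq j\leq3$, we get $\cS_q\in\Ku(X)$.
Since $\OO_M(-1)$ is acyclic and $M$ spans $\P(W)$, morphisms between such cokernels
are the same on $M$ as on $\P(W)$: in both cases they are pairs of constant matrices
intertwining the matrices of linear forms. This gives the assertions on morphisms
and simplicity.

For the Euler characteristic we may take $q$ nondegenerate. By \eqref{eq:spinor}, we
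have $\chi_{Q^7}(\cS,\cS(-j))=(-1)^j$ for $0\leq j\leq5$. The resolution
$0\to\OO(-5)\to\OO(-3)^5\to\OO(-2)^5\to\OO$ of $\OO_X$ on $Q^7$ then gives
$\chi(\cS_q,\cS_q)=1-5-5+1=-8$.
\end{proof}

\subsection{Two symmetries of the Kuznetsov component}\label{subsec:symm}

Put $E_0=\OO_X$, $E_1=\cU^\vee$, $E_{i+2}=E_i(1)$, and
$\cK_i=\langle E_i,\dots,E_{i+3}\rangle^\perp$, so that $\cK_0=\Ku(X)$. The left and right
mutations through $E_i$ are inverse equivalences $L_i:\cK_{i+1}\to\cK_i$ and
$R_i:\cK_i\to\cK_{i+1}$. The functor $E\mapsto E^\vee(-1)$ sends $E_i$ to $E_{-2-i}$ and, by
Serre duality, $\cK_i$ to $\cK_{-1-i}$. It turns $L_i$ into $R_{-2-i}$. We obtain an
autoequivalence and an anti-autoequivalence of $\Ku(X)$,
\[
\Pi E=L_0L_1(E(1))[-1],\qquad \DD E=R_{-1}(E^\vee(-1)).
\]
We have $\Pi^2\cong\mathrm{id}$ by \cite[\S3]{Kuz}. The two functors commute, since
\[
\DD\Pi E\cong R_{-1}R_{-2}\bigl((\DD E)(-1)\bigr)[1]\cong\Pi^{-1}\DD E.
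\]
For $E,E'\in\Ku(X)$ we have $\Ext^\bullet(E',E_{-1})=0$, and therefore
\begin{equation}\label{eq:bilinear}
\Hom(E',\DD E)=\Hom(E'\otimes E,\OO_X(-1)).
\end{equation}
The bilinear forms on spinor bundles give $\DD\cS_q\cong\cS_q$ and $\DD\cT_q\cong\cT_q$. The
sequence $0\to\cT_q\to\OO_X^8\to\cT_q(1)\to0$ gives $\Pi\cT_q\cong\cT_q$.

\section{Self-dual bundles on K3 surfaces of degree 52}\label{sec:K3}

Let $S$ be a K3 surface with $\Pic(S)=\Z H$ and $H^2=52$. We abbreviate the Mukai
vector $(r,cH,s)$ to $(r,c,s)$. Its square is $52c^2-2rs$ and its \textsl{slope} is
$c/r$. Let $M(v)$ be the moduli space of Gieseker semistable sheaves with Mukai vector
$v$. We will use the vectors
\[
\lambda=(5,1,5),\qquad \nu=(1,0,-1),\qquad a=(8,2,13),
\]
which satisfy $\lambda^2=\nu^2=2$, $\lambda.\nu=a^2=0$, $\lambda.a=-1$, and $\nu.a=-5$.

The spaces $M(\lambda)$ and $M(a)$ are irreducible smooth projective symplectic varieties
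of dimensions 4 and 2, see \cite[Ch.~6]{HL}, \cite[Thm.~1.5]{PPZ}. Their points are
slope stable vector bundles. Indeed, a stable sheaf has $v^2\geq-2$. This excludes two slope
stable factors $(4,1,s)$ and $(4,1,13-s)$ of a sheaf in $M(a)$, and in both cases it
excludes a strictly larger double dual.

\subsection{A ray of stability conditions}

For $y\geq1$, let $\sigma_y$ be Bridgeland's geometric stability condition
\cite[\S6]{Bri} with $\beta+i\omega=\frac{5+iy}{26}H$. Its central charge $Z_y$ has imaginary
part $\frac{y}{13}\,d(v)$, where
\[
d(r,c,s)=26c-5r.
\]
A vector with $d=0$ has the form $(26j,5j,s)$, so its square is divisible by 13. In
particular it is not spherical, so $\sigma_y$ is well defined. The derived dual
exchanges $\sigma_y$, up to shift, with the stability condition for $\frac{-5+iy}{26}H$. The
next lemma also holds on this mirror ray, with $d=26c+5r$.

\begin{lemma}\label{lem:ray}
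Let $v=\lambda$, or let $v$ be primitive and isotropic of positive rank with $0<d(v)<13$. Up to
even shifts, the $\sigma_1$-semistable objects of class $v$ are the sheaves in $M(v)$, and they
are $\sigma_1$-stable.
\end{lemma}

\begin{proof}
For $y\gg0$ the semistable objects are as described, by \cite[Prop.~14.2]{Bri}. So it suffices
to show that no object of class $v$ is strictly $\sigma_y$-semistable. The classes $v_i$ of its
stable factors would satisfy $0<d(v_i)<d(v)$. This settles the case of $\lambda$, since
$d(\lambda)=1$.

If $v^2=0$, choose $i$ with $k=-v.v_i\geq0$. The vector $\delta=d(v)v_i-d(v_i)v$ is nonzero since $v$
is primitive. It lies in the kernel of $Z_y$, which is negative definite, so
\[
\delta^2=d(v)^2v_i^2+2k\,d(v)d(v_i)<0.
\]
Hence $v_i^2=-2$ and $\delta^2=-2d(v)\bigl(d(v)-k\,d(v_i)\bigr)$. The last two factors lie between 1
and 12, whereas $13\mid\delta^2$ because $d(\delta)=0$.
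\end{proof}

\subsection{The associated K3 surface}

Let $\Stab^\dagger(S)$ be the component of the stability manifold that contains $\sigma_1$. Its
quotient $\Delta$ by $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$ is a covering of the complement
$\mathfrak h^\circ$ of a discrete set in the upper half plane. The latter parametrizes the positive
definite planes in the real algebraic Mukai lattice.

\begin{theorem}[{Bayer--Bridgeland \cite[Thms.~1.1, 1.3]{BB}}]\label{thm:BB}
Every autoequivalence of $\Db(S)$ preserves $\Stab^\dagger(S)$. The covering
$\Delta\to\mathfrak h^\circ$ is universal, and its deck transformations are induced by
autoequivalences acting trivially on cohomology.
\end{theorem}

For $E\in\Db(S)$, define $M_E$ by the triangle $M_E\to R\Gamma(E)\otimes\OO_S\to E$. The reflection of
\cite{Mar}, \cite{OG} is the anti-autoequivalence $\DD_SE=M_E^\vee$. It acts on Mukai vectors by
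$(r,c,s)\mapsto(s,c,r)$ and sends $\OO_x$ to $I_x^\vee$. If $I$ is the ideal of the diagonal, then
\begin{equation}\label{eq:bilinearS}
\Ext^i(\DD_SE,E')=H^i\bigl(S\times S,I\otimes(E\boxtimes E')\bigr).
\end{equation}

Until the end of Section~\ref{sec:maps}, we assume that $X$ is ordinary and that $H^{2,2}(X,\Z)$ has
rank 3 and discriminant 52. We fix a quadric of corank 2 and denote its bundle $\cT_q$ by $\cT_0$.

\begin{prop}\label{prop:equiv}
There are a K3 surface $S$ as above and an equivalence $\Phi:\Ku(X)\to\Db(S)$ such that
$T=\Phi(\cT_0)$ lies in $M(\lambda)$ and $\Phi\DD\cong\DD_S\Phi$. Moreover, $\DD_S$ sends $\sigma_1$-stable objects
of phase $\phi$ to $\sigma_1$-stable objects of phase $2\phi(T)-\phi$.
\end{prop}

\begin{proof}
The algebraic Mukai lattice $N(X)$ of $\Ku(X)$ is even, of signature $(2,1)$ and determinant $-52$. It
contains a primitive sublattice $\Lambda\cong\mathrm{diag}(2,2)$, whose orthogonal complement consists of
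the classes with Chern character in the vanishing cohomology $H^4(X)_{00}$, see \cite{KP}, \cite{Pert}.
The Chern character of $\cT_0$ is a polynomial in the hyperplane class, so $[\cT_0]\in\Lambda$, and
$[\cT_0]^2=2$ by Lemma~\ref{lem:spinor}. Let $\lambda'\in\Lambda$ be one of the two vectors of square 2
orthogonal to it. The value of the determinant shows that $[\cT_0],\lambda'$ extend to a basis of $N(X)$
with Gram matrix
\[
\begin{pmatrix}2&0&1\\0&2&1\\1&1&-12\end{pmatrix}.
\]
This is also the Gram matrix of the basis $\lambda,\nu,(16,3,15)$ of our lattice of Mukai vectors.

In particular $N(X)$ contains a hyperbolic plane, so $\Ku(X)$ is the derived category of a K3 surface
\cite[Thm.~1.9]{PPZ}. By surjectivity of the period map, the isometry just described extends to a Hodge
isometry onto the Mukai lattice of a K3 surface $S$ of degree 52. For one of the two choices of $\lambda'$
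it preserves orientation, and is then induced by an equivalence $\Phi$ \cite[Ch.~10]{Huy}. We transport
$\Pi$ and $\DD$ to $\Db(S)$.

By their definitions, $\Pi$ and $\DD$ act on $\Lambda^\perp$ by $-1$ and $+1$, respectively. Both fix $\lambda$.
Equivalences preserve the orientation of positive planes and anti-equivalences reverse it, so
$\Pi\nu=\nu$ and $\DD\nu=-\nu$. Thus $\DD$ and $\DD_S$ agree on Mukai vectors.

We next use a fixed point argument, as in Fan--Lai \cite{FL}. By Theorem~\ref{thm:BB}, $\Delta$ is a disc
on which $\Pi$ acts as a nontrivial holomorphic involution. So $\Pi$ has a unique fixed point. It lies over
the plane $\Lambda_{\mathbb R}$, and so does $\sigma_1$, because
\begin{equation}\label{eq:Z}
Z_1(v)=\tfrac{5+i}{26}\,(\lambda.v-i\,\nu.v).
\end{equation}
After composing $\Phi$ with a deck transformation, the fixed point is the class of $\sigma_1$. As $\Pi$
preserves $Z_1$ and has order 2, it fixes $\sigma_1$ itself. As $\DD$ commutes with $\Pi$, it fixes the class
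of $\sigma_1$. By \eqref{eq:Z}, it therefore preserves stable objects and acts on phases by a reflection.

Since $\Pi T\cong T$, every Harder--Narasimhan factor of $T$ is $\Pi$-invariant. Its class is then a nonzero
element of $\Lambda$, so its $\Ext^1$ with itself has dimension at least 4. By Mukai's lemma
\cite[\S2]{BB}, the sum of these dimensions is at most $\dim\Ext^1(T,T)=4$. Hence $T$ is
$\sigma_1$-semistable, and after an even shift of $\Phi$ we have $T\in M(\lambda)$ by Lemma~\ref{lem:ray}. Since
$\DD T\cong T$, the reflection on phases is $\phi\mapsto2\phi(T)-\phi$.

Finally, $\DD\OO_x$ is $\sigma_1$-stable of class $(1,0,0)$. By Lemma~\ref{lem:ray} on the mirror ray, where
$d=5$, its dual is an even shift of the ideal sheaf of a point. So $\DD_S^{-1}\DD$ sends skyscraper sheaves
to shifts of skyscraper sheaves and acts trivially on Mukai vectors. As $S$ has no nontrivial
automorphisms, $\DD\cong\DD_S[2k]$ for some $k$. The complex $M_T$ has cohomology only in degrees 0 and 1,
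so $\DD T\cong T$ forces $k=0$.
\end{proof}

We put $F_q=\Phi(\cS_q)$.

\begin{prop}\label{prop:selfdual}
For general $q$ of corank $1$, the object $F_q$ is a direct sum of two bundles in $M(\lambda)$. For general
$q\in V_6$, the object $F=F_q$ is a slope stable bundle of class $2\lambda$, and there is an exact sequence
\begin{equation}\label{eq:lagr}
0\to G\to V\otimes\OO_S\to F\to0,\qquad V=H^0(F),
\end{equation}
in which $G$ is Lagrangian for a nondegenerate symmetric form on $V\cong\C^{20}$. In particular,
$F=G^\vee$.
\end{prop}

\begin{proof}
In both cases $F_q$ specializes to $T^{\oplus2}$, so it is a Gieseker semistable bundle by openness. This
proves the first statement.

Suppose that the general $F$ is not slope stable. It then has slope stable factors of classes $(5,1,s)$ and
$(5,1,10-s)$, and $v^2\geq-2$ forces $s=5$. So there is an extension $0\to F_1\to F\to F_2\to0$ with
$F_i\in M(\lambda)$. As $F$ is simple, it is nonsplit and $F_1\not\cong F_2$. Thus $F_1$ is the unique
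$\sigma_1$-stable subobject of $F$ of the same phase, and $\DD_SF\cong F$ gives $F_2\cong\DD_SF_1$. Since
$\dim\Ext^1(F_2,F_1)=2$ and the $F_q$ are pairwise nonisomorphic, the rational map
$\P(V_6)\dashrightarrow M(\lambda)$ sending $[q]$ to $F_1$ has general fibers of dimension at most 1. So it is
dominant, which is impossible since $M(\lambda)$ is symplectic.

Now let $E$ be $F$ or $T$. An isomorphism $\DD_SE\to E$ identifies $M_E$ with the bundle $E^\vee$, so $E$ is
globally generated and has no higher cohomology. By \eqref{eq:bilinearS}, this isomorphism is a tensor
\[
b\in\ker\bigl(H^0(E)\otimes H^0(E)\to H^0(E\otimes E)\bigr),
\]
which is symmetric or skew-symmetric because $E$ is simple. The bundle $M_E$ is contained in
$\mathrm{im}(b)\otimes\OO_S$, and $E$ has no trivial quotient, so $b$ is nondegenerate. Then $M_E$ is
Lagrangian for the inverse form on $H^0(E)$.

For $E=T$ the form cannot be symmetric. Indeed, the determinant of the tautological bundle on a maximal
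orthogonal grassmannian is a square, whereas $\det T=H$. It remains to see that $T$ and $F$ have opposite
signs. The symmetries of \eqref{eq:bilinear} and \eqref{eq:bilinearS} define natural isomorphisms
$\mathrm{id}\to\DD^2$ and $\DD_S^2\to\mathrm{id}$. Their composite is an automorphism $c$ of the identity functor
of $\Db(S)$. The signs of a simple self-dual object $E$ with respect to \eqref{eq:bilinear} and
\eqref{eq:bilinearS} differ by the scalar $c_E$. Since $T$ and $F$ have nonzero maps to $\OO_x$, naturality
gives $c_T=c_{\OO_x}=c_F$. As $\cT_0$ and $\cS_q$ have opposite signs, so do $T$ and $F$.
\end{proof}

\section{Maps to a semirigid bundle}\label{sec:maps}

We will use the two-forms of Mukai and Mumford, see \cite[Ch.~10]{HL}. Fix a symplectic form $\omega$ on $S$.
A flat family $\cE$ of sheaves on $S$ over a smooth base $R$ defines a two-form $\tau(\cE)$ on $R$, by pairing
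$\omega$ with the component of $\ch_2(\cE)$ in $H^2(\OO_S)\otimes H^0(\Omega^2_R)$. This form is additive in exact
sequences, is unchanged by dualizing a family of bundles, and vanishes for constant families. For the
structure sheaf of the graph of $x:R\to S$ it is $x^*\omega$. For a family of stable sheaves it is a nonzero
constant multiple of the pullback of the symplectic form on the moduli space. In working with these forms we
pass to \'etale covers of open subsets of the base as needed.

\begin{lemma}\label{lem:vanishing}
For general $q\in V_6$ and $A\in M(a)$, we have $\Ext^1(A,F_q)=0$ and $\dim\Hom(F_q,A)=2$.
\end{lemma}

\begin{proof}
Consider a nonsplit extension $0\to F_1\to P\to A\to0$ with $F_1\in M(\lambda)$. Its class $(13,3,18)$ is isotropic.
A destabilizing saturated subsheaf of $P$ has rank at most 12 and slope at least $3/13$, hence slope at least
$1/4$. It must therefore meet $F_1$ trivially and map isomorphically to $A$, splitting the extension. So $P$ is
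slope stable.

If such extensions existed for general $(F_1,A)$, we would have a family in which $\tau(P)=\tau(F_1)+\tau(A)$ has rank
6. But $\tau(P)$ is pulled back from a surface. Hence $\Ext^1(A,F_1)=0$ for general $A$ and all $F_1$ outside a
subset of $M(\lambda)$ of dimension at most 3.

By Lemma~\ref{lem:spinor}, a given $F_1$ is a summand of $F_q$ for at most one $[q]$. The quadrics of corank 1 form a
fourfold, so $\Ext^1(A,F_q)=0$ for a general one by Proposition~\ref{prop:selfdual}. By semicontinuity the same holds
for general $q\in V_6$. Finally, $\Hom(A,F_q)=0$ by stability, and $\chi(F_q,A)=-2\lambda.a=2$.
\end{proof}

For general $A$, let $Y_A$ be the variety of pairs $([q],[e])$ with $q$ general and $[e]\in\P(\Hom(F_q,A))$. It is a
conic bundle over an open subset of $\P(V_6)$, so $\dim Y_A=6$.

\begin{lemma}\label{lem:class}
The generic fiber of $Y_A\to\P(V_6)$ is a conic of class $\alpha$.
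\end{lemma}

\begin{proof}
The even Clifford algebra $C_0$ of the generic quadric is central simple of degree 16 over $K$. The cokernel $\cE$ of
Clifford multiplication $C_0\otimes\OO(-2)\to C_1\otimes\OO(-1)$ on $X_K$ is a $C_0$-module, which becomes
$\cS_q^{\oplus16}$ over $\overline K$. So $\Hom(\Phi\cE,A_K)$ is a $C_0$-module of dimension 32. The generic fiber is its
variety of submodules of dimension 16, which is the Severi--Brauer variety of a quaternion algebra Brauer equivalent to
$C_0$.
\end{proof}

\subsection{The kernel}

Fix a point of $Y_A$, represented by $e:F\to A$. By stability, the image of $e$ has rank at most 8 and slope in
$(1/5,1/4]$. So it has slope $1/4$, and rank 8 since $A$ is slope stable. Thus $e$ is surjective outside a finite set.
Putting $B=A^\vee$ and dualizing, we obtain
\begin{equation}\label{eq:E}
0\to B\to G\xrightarrow{\ \pi\ }E\to0,
\end{equation}
where $E$ is torsion free of class $(2,0,-3)$, and its dual sheaf is $E^*=\ker e$. We have
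$\Hom(G,B)=\Ext^1(G,B)=0$ by Lemma~\ref{lem:vanishing}, and therefore
\begin{equation}\label{eq:ext}
\Ext^1(E,B)=\C,\qquad \Hom(G,E)=\C.
\end{equation}
So $E$ is simple, and it determines $G$ and the subsheaf $B\subset G$. By Lemma~\ref{lem:spinor}, \emph{the isomorphism
class of $E$ determines the point of $Y_A$}.

The following is the main step, and it is where the symmetry of the form $\langle\ ,\ \rangle$ on $V$ is used.

\begin{prop}\label{prop:kernel}
There is an isotropic plane $J\subset V=H^0(F)$ such that evaluation gives an isomorphism $J\otimes\OO_S\to\ker e$.
\end{prop}

\begin{proof}
Since $\det E\cong\OO_S$, the wedge product gives an embedding $\iota:E\to E^*\subset F$ with $\iota(x)(x)=0$. On an open
cover of $S$, choose splittings $s_i:F\to V\otimes\OO_S$ of \eqref{eq:lagr} with Lagrangian image. The differences
$s_i-s_j:G^\vee\to G$ are skew-symmetric. As $E$ has rank 2, the endomorphism $\pi(s_i-s_j)\iota$ of $E$ is multiplication
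by a function $f_{ij}$. This is clear where $E$ is locally free, and it extends over the remaining finite set.

Since $H^1(\OO_S)=0$, we can write $f_{ij}=f_i-f_j$. Let $\kappa:E=G/B\to(V\otimes\OO_S)/B$ be the inclusion. The maps
$s_i\iota-f_i\kappa$ glue to a map $E\to(V\otimes\OO_S)/B$. The obstruction to lifting it to $V\otimes\OO_S$ lies in
$\Ext^1(E,B)$. By \eqref{eq:ext}, this group is spanned by the class of \eqref{eq:E}, which is the obstruction to lifting
$\kappa$. So after adding one constant to all the $f_i$, there is a lift $\theta:E\to V\otimes\OO_S$. Its composite with
evaluation is $\iota$.

Locally, $\theta(x)=s_i\iota(x)+g$ with $g\in G$ and $\pi(g)=-f_ix$. Hence
\[
\langle\theta(x),\theta(x)\rangle=-2f_i\,\iota(x)(x)=0.
\]
The map $\theta$ extends to an injection $E^{**}\to V\otimes\OO_S$. Its composite with a general projection to
$\OO_S^{\oplus2}$ has nonzero constant determinant, so it is an isomorphism. Thus $\theta(E^{**})=J\otimes\OO_S$ for a plane
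$J$, which is isotropic by the computation above. Finally, $\iota$ extends to an isomorphism $E^{**}\to E^*=\ker e$.
\end{proof}

Consequently $E$ is the image of the pairing $G\to J^\vee\otimes\OO_S$, and
\[
C=(J^\vee\otimes\OO_S)/E
\]
is a sheaf of length 5.

\begin{lemma}\label{lem:cyclic}
For general $A$ and a general point of $Y_A$, we have $C\cong\OO_Z$ for some $Z\in S^{[5]}$.
\end{lemma}

\begin{proof}
Let $A$ and the point of $Y_A$ both vary, and let $\sum_{i=1}^km_ix_i$ be the cycle of $C$, with the $x_i$ distinct. By
\eqref{eq:lagr} we have $2\tau(G)=\tau(G)+\tau(F)=0$. Hence
\[
\sum m_i\,x_i^*\omega=\tau(C)=-\tau(E)=\tau(B).
\]
This form has rank 2 and its kernel is the tangent space of $Y_A$. Let $t$ be the dimension of the image of $Y_A$ in $S^k$,
and equip $S^k$ with the symplectic form $\sum m_i\,\mathrm{pr}_i^*\omega$. The tangent space to the image of the whole family
then has dimension $t+2$ and a radical of dimension $t$. Therefore $t\leq2k-(t+2)$, that is, $t\leq k-1$. So the sheaves $E$
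arising from $Y_A$ with a given general cycle depend on at least $7-k$ moduli.

On the other hand, the subsheaves of $\OO_S^{\oplus2}$ whose quotient has this cycle form an irreducible variety of dimension
$\sum(2m_i-1)=10-k$, by Ellingsrud--Lehn \cite{EL}. Each simple one has a three-dimensional $\mathrm{PGL}_2$-orbit. So the
subsheaves arising from $Y_A$ are dense in this variety, and they meet the nonempty open subset where the quotient is a
structure sheaf.
\end{proof}

When $C\cong\OO_Z$, a general line in $J^\vee$ generates $C$. So pairing with a general $\varphi\in J$ gives an exact sequence
\begin{equation}\label{eq:IZ}
0\to I_Z\to E\xrightarrow{\ \varphi\ }\OO_S\to0,
\end{equation}
which is nonsplit since $E$ is simple.

\subsection{A five-dimensional space of quadrics}

Consider the space
\[
N_A=\ker\bigl(\Sym^2H^0(A)\to H^0(\Sym^2A)\bigr)
\]
of quadrics containing the scroll defined by $A$.

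\begin{lemma}\label{lem:five}
We have $\dim N_A=5$.
\end{lemma}

\begin{proof}
As $d(a)=12$, the bundle $A$ is $\sigma_1$-stable by Lemma~\ref{lem:ray}. Both $A$ and $T$ lie in the heart of $\sigma_1$, and
$Z_1(a)/Z_1(\lambda)=(-1+5i)/2$ by \eqref{eq:Z}. So $\phi(A)-\phi(T)>1/2$, and Proposition~\ref{prop:equiv} gives
$\phi(A)-\phi(\DD_SA)>1$. Hence
\[
\Ext^i(\DD_SA,A)=\Hom(A,\DD_SA[2-i])^\vee=0\qquad\text{for } i\geq1.
\]
By \eqref{eq:bilinearS}, the sheaf $I\otimes(A\boxtimes A)$ has no higher cohomology. Its symmetric sections form $N_A$. Taking
Euler characteristics of symmetric parts, we find
\[
\dim N_A=\binom{\chi(A)+1}{2}-\chi(\Sym^2A).
\]
Here $\chi(A)=21$, $\ch_2(A)=5$, and $c_1(A)^2=208$. The bundle $\Sym^2A$ has rank 36 and $\ch_2=10\cdot5+208/2=154$, so
$\chi(\Sym^2A)=226$. Thus $\dim N_A=231-226=5$.
\end{proof}

Let $b\in\Sym^2V$ be the inverse of the form on $V$, and let $n\in\Sym^2H^0(A)$ be its image under $e$. Since $b$ maps to zero in
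$H^0(\Sym^2F)$, we have $n\in N_A$. The kernel of $e:V\to H^0(A)$ is $J$. So $n$, viewed as a map $H^0(A)^\vee\to H^0(A)$, has image
\[
\mathrm{im}(n)=e(J^\perp)\cong J^\perp/J,
\]
of dimension 16. In particular $n\neq0$, and we obtain a morphism $Y_A\to\P(N_A)=\P^4$. Let $A_n\subset A$ be the subsheaf generated
by $\mathrm{im}(n)$.

\begin{lemma}\label{lem:ann}
If $C\cong\OO_Z$, then $I_Z$ is the annihilator of $A/A_n$. In particular, $[n]$ determines $Z$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:kernel} we have
\[
e(F)/A_n\cong(V\otimes\OO_S)/(G+J^\perp\otimes\OO_S)\cong C,
\]
so the annihilator is contained in $I_Z$.

For the converse, choose a basis $\varphi,\psi$ of $J$ with $\varphi$ as in \eqref{eq:IZ}. Since $\langle\varphi,-\rangle:G\to\OO_S$ is
surjective, its kernel $G'$ embeds as a Lagrangian subbundle of $V'\otimes\OO_S$, where $V'=\varphi^\perp/\C\varphi$. The map
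$\langle\psi,-\rangle:G'\to\OO_S$ has kernel $B$ and image $I_Z$. Work locally, and choose a Lagrangian complement, so that
$V'\otimes\OO_S=G'\oplus G'^\vee$. Let $g_0$ be the component of $\psi$ in $G'$. Then
$0=\langle\psi,\psi\rangle=2\langle\psi,g_0\rangle$, so $g_0\in B$.

Let $u$ be a local section of $A=B^\vee$, and let $f=\langle\psi,g\rangle\in I_Z$ with $g\in G'$. Define $\xi\in G'^\vee$ by
\[
\xi(g')=u\bigl(fg'-\langle\psi,g'\rangle g\bigr),
\]
and put $h=\xi-u(g_0)g$. Then $\langle h,\psi\rangle=\xi(g_0)-u(g_0)f=0$, so $h$ lifts to a local section of $J^\perp\otimes\OO_S$.
Its image in $A$ is $\langle h,-\rangle|_B=fu$. Hence $I_ZA\subset A_n$.
\end{proof}

\section{Rationality of the Hilbert square}

We can now compare the two fibrations of $Y_A$.

\begin{theorem}\label{thm:Y}
Let $X$ be an ordinary GM fourfold such that $H^{2,2}(X,\Z)$ has rank $3$ and discriminant $52$, and let $A\in M(a)$ be general.
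Then $Y_A\times\P^1$ is rational.
\end{theorem}

\begin{proof}
Let $Y'\to Y_A$ be the bundle with fibers $\P(J)$. It is Zariski locally trivial, since $J^\vee\cong e(V)/\mathrm{im}(n)$ and these
subquotients of $H^0(A)$ form a vector bundle on $Y_A$. So $Y'$ is birational to $Y_A\times\P^1$ and has dimension 7.

For every $Z\in S^{[5]}$, the space $\Ext^1(\OO_S,I_Z)=H^0(\OO_Z)/\C$ has dimension 4. These spaces form a vector bundle on $S^{[5]}$;
let $\mathcal P$ be its projectivization. By Lemma~\ref{lem:cyclic}, the extensions \eqref{eq:IZ} define a rational map
$Y'\dashrightarrow\mathcal P$. It is generically injective, because $E$ is simple and determines the point of $Y_A$.

Let $\mathcal Z\subset S^{[5]}$ and $P\subset\P(N_A)$ be the closures of the images of $Y'$. By Lemma~\ref{lem:ann}, we have
inclusions
\[
\C(\mathcal Z)\subset\C(P)\subset\C(Y').
\]
Together with Lemma~\ref{lem:five}, this gives
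\[
7=\dim Y'\leq\dim\mathcal Z+3\leq\dim P+3\leq7.
\]
So $P=\P(N_A)$, the extension $\C(P)/\C(\mathcal Z)$ is algebraic, and $Y'$ is birational to $\mathcal P|_{\mathcal Z}$. The last fact
says that $\C(Y')$ is purely transcendental over $\C(\mathcal Z)$, which forces $\C(\mathcal Z)=\C(P)$. Hence $Y'$ is birational to
$\P^4\times\P^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $X$ be as in Theorem~\ref{thm:Y}. A Severi--Brauer threefold whose class is that of a conic is birational to the product of
this conic with $\P^2$. By Proposition~\ref{prop:SB} and Lemma~\ref{lem:class}, the variety $X^{[2]}$ is therefore birational to
$Y_A\times\P^2$, which is rational. By Lemma~\ref{lem:square}, so is $X\times\P^4$.

Now let $X$ be any GM fourfold of discriminant 52. Its deformation space is smooth, the local period map is a submersion, and the
fourfolds that are not ordinary have codimension 2, see \cite[\S\S3--4]{DIM}. So $X$ lies in a smooth projective family over an
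irreducible base whose very general member is as in Theorem~\ref{thm:Y}. Rationality specializes in smooth projective families, by
Kontsevich and Tschinkel \cite{KT}. Applying this to the families of Hilbert squares and of products with $\P^4$ completes the proof.
\end{proof}

\begin{remark}
When $Z$ is reduced, a sheaf $E\subset\OO_S^{\oplus2}$ with quotient $\OO_Z$ is given by five points of $\P^1$ up to $\mathrm{PGL}_2$. The
moduli space of these sheaves is thus birational to a quintic del Pezzo surface, and the space $\P(\Ext^1(\OO_S,I_Z))$ used above is
birational to a $\P^1$-bundle over it.
\end{remark}

\end{document}
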